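# Minimal Models for Link Cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** A link of $\mu$ spheres of dimension $2q-1\ge3$ in $S^{2q+1}$ determines a triple: the largest residually nilpotent quotient $G$ of its group, the conjugacy classes of its meridians, and the Witt class of its Blanchfield form over $\mathbb QG$. This triple changes under cobordism. We prove that it contains a minimal triple, unique up to isomorphism, and that two links are cobordant if and only if their minimal triples are isomorphic. The links are arbitrary; they need not be boundary links or homology boundary links. For $q\ge3$ we also determine which triples arise, which gives an algebraic description of the set of link cobordism classes.

The main step is a rigidity theorem for subgroups that carry the homology of a parafree group. Its proof shows that an isomorphism between certain simple link modules forces a pair of surface subgroups to exist.

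## 1. Introduction

An $n$-dimensional $\mu$-component link is an ordered, oriented, smooth submanifold of $S^{n+2}$ homeomorphic to $\mu$ disjoint copies of $S^n$. Two links are *cobordant* if they are the ends of a submanifold of $S^{n+2}\times[0,1]$ homeomorphic to $\mu$ disjoint copies of $S^n\times[0,1]$. We classify links up to cobordism for odd $n\ge3$. The set of cobordism classes is denoted $C(n,\mu)$.

### 1.1. Knots and Boundary Links

Levine [Le1] classified odd-dimensional knots by Witt classes of Seifert forms, and Kearton [Ke] recast the answer in terms of Blanchfield forms. For boundary links equipped with a map to the free group $F_\mu$, the corresponding reductions to algebra are due to Cappell and Shaneson [CS2], Ko [Ko], Mio [Mi] and Duval [Du]. Sheiham [Sh] found complete invariants of the resulting Witt group by splitting it into Witt groups of division algebras. He records the computation of $C(n,\mu)$ itself, for $\mu\ge2$, as an important open problem.

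### 1.2. Arbitrary Links

Cochran and Orr showed that many links are not cobordant to boundary links [CO1]. They also classified homology boundary links of a fixed pattern under a restricted form of cobordism [CO2]. For general links, Le Dimet [LD] replaced the wedge of circles by its Vogel localization, whose fundamental group is Levine's algebraic closure of $F_\mu$ [Le2]. Recent work in the classical dimension includes [CCS].

Two difficulties separate such a reduction from a classification. First, the group over which two links must be compared comes from the unknown cobordism. Second, the comparison is made only up to an automorphism of the algebraic closure, and these automorphisms are poorly understood. We show that the comparison can always be made in a common *subgroup* of two groups read off from the links, and that there is a canonical smallest choice.

## 2. Main Results

Fix $q\ge2$ and put $n=2q-1$ and $\epsilon=(-1)^{q+1}$.

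A group $P$ is *parafree* if it is finitely generated, residually nilpotent, and has the same lower central quotients as $F_\mu$. A homomorphism of parafree groups is *dense* if it induces an isomorphism on $H_1(\,\cdot\,;\mathbb Z)$. It then induces isomorphisms of all lower central quotients, so it is injective. Its image is called a *dense subgroup*.

Let $k$ be a field or $\mathbb Z$. A *link module* over $kG$ is a module $M$ with $H_*(G;M)=0$ which has a resolution $0\to P_1\to P_0\to M\to0$ by finitely generated projectives. Its dual is $M^\vee=\operatorname{Ext}^1_{kG}(M,kG)$. Let $W^\epsilon(P)$ be the Witt group of non-singular $\epsilon$-hermitian forms $M\to M^\vee$ on link modules over $\mathbb QP$.

**Definition 2.1.** A *triple* $(P,m,\omega)$ consists of a parafree group $P$, conjugacy classes $m_1,\dots,m_\mu$ which give a basis of $H_1(P)$, and a class $\omega\in W^\epsilon(P)$. A *morphism* of triples is a homomorphism which respects $\omega$ and each $m_i$; it is necessarily dense. If there is a morphism $T'\to T$, we call $T'$ an *ancestor* of $T$. A triple is *minimal* if it is isomorphic to all its ancestors.

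Let $L$ be an $n$-dimensional link with exterior $X$ and group $\pi$. Let $G=\pi/\gamma_\infty\pi$, where $\gamma_\infty\pi$ is the intersection of the lower central series. Then $G$ is parafree by Stallings' theorem [St]. The triple $T(L)$ consists of $G$, the meridians, and the Witt class of the Blanchfield form on $H_q(X;\mathbb QG)$; see section 8.1.

**Theorem A.** *Let $q\ge2$. Two $\mu$-component links $L^0$ and $L^1$ of dimension $2q-1$ are cobordant if and only if the minimal ancestors of $T(L^0)$ and $T(L^1)$ are isomorphic.*

This rests on the following algebraic theorem.

**Theorem B.** *i) Any two ancestors of a triple have a common ancestor.*

*ii) Every triple has a minimal ancestor, which is unique up to isomorphism.*

Call $\omega$ *integral* if it is a sum of classes of two kinds: linking forms presented by $\epsilon$-quadratic forms over $\mathbb ZP$ which become non-singular over $\mathbb Z$, and Blanchfield forms of $n$-knots induced from the subgroups $\langle m_i\rangle$.

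**Theorem C.** *Let $q\ge3$. A triple $(P,m,\omega)$ is the triple of a link if and only if the $m_i$ normally generate $P$ and $\omega$ is integral. Hence $C(2q-1,\mu)$ is in bijection with the isomorphism classes of minimal ancestors of such triples.*

Thus every cobordism class has a canonical group, which embeds in $\pi/\gamma_\infty\pi$ for every link in the class. The remaining datum $\omega$ is of the kind Sheiham studied. By proposition 4.1 and hermitian devissage [Sh, chapter 5],
$$W^\epsilon(P)\cong\bigoplus_M W^1(\operatorname{End}M),$$
where $M$ runs over the simple $\epsilon$-self-dual link modules and each $\operatorname{End}M$ is a finite-dimensional division $\mathbb Q$-algebra. So $\omega$ is determined by the signatures and number theory invariants of [Sh, chapter 11].

**Knot Theory Example 2.2.** If $\mu=1$ then $P=\mathbb Z$ and every triple is minimal. Theorem A becomes the theorem of Levine and Kearton, which we use in the proof.

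We do not give an algorithm to compute minimal triples or to test them for isomorphism, and we prove nothing about $q=1$.

### 2.1. Section Summaries

Section 3 establishes the finiteness properties of parafree groups which we need. Section 4 shows that link modules form an abelian category and compares rational with integral coefficients. Section 5 finds the subgroups on which a Witt class is supported. Sections 6 and 7 prove the two parts of theorem B. Section 8 deduces theorems A and C by surgery.

## 3. Parafree Groups

The results of this section serve only as tools. They include the finitely generated case of Baumslag's parafree conjecture. Fisher and Klinge [FK] obtain virtual free-by-cyclic structures by assuming that conjecture, so we include a proof. The method follows Kielak [Ki] and Fisher [F2].

From now on $P$ is parafree. It embeds in its pro-$p$ completion, which is free for every prime $p$. The centralizer of a non-trivial element of $P$ is cyclic: it lies in a procyclic group, and therefore embeds as a rank one subgroup of a lower central factor. The mod $p$ derived series shows that $P$ is RFRS, since the abelianizations of its terms have no $p$-torsion (cf. [J2]).

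For a field $k$ and a subgroup $G\le P$, let $\mathcal D_G$ be the Hughes-free division ring of fractions of $kG$. We use the following standard facts (see [J1]).

- A square matrix over $kG$ with invertible augmentation is invertible over $\mathcal D_G$.
- If $G'\le G$ has finite index, then $\mathcal D_G=\mathcal D_{G'}\otimes_{kG'}kG$.
- If $G=N\rtimes\langle t\rangle$, then $\mathcal D_G$ embeds in the skew Laurent series rings $\mathcal D_N((t))$ and $\mathcal D_N((t^{-1}))$.
- If $k=\mathbb Q$, then $\dim H_i(G;\mathcal D_G)$ is the $L^2$-Betti number $b_i^{(2)}(G)$.

We also use the following observation, obtained by writing generators in terms of themselves with coefficients in the augmentation ideal.

**(N)** *A finitely generated module with zero coinvariants is a quotient of the cokernel of a square matrix with invertible augmentation.*

**Lemma 3.1.** *Let $I$ be the augmentation ideal of $\mathbb QP$.*

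*i) If $x_1,\dots,x_\mu$ give a basis of $H_1(P)$, then the $x_i-1$ form a basis of $\mathcal D_P\otimes I$.*

*ii) If $ab\ne ba$, then $a-1$ and $b-1$ are linearly independent in $\mathcal D_P\otimes I$.*

*Proof.* Let $G$ be the preimage in $P$ of an open subgroup of the pro-$p$ completion, and let $x_1,\dots,x_r$ give a basis of $H_1(G;\mathbb F_p)$. By (N), the $x_i-1$ span $\mathcal D_G\otimes I_G$. A normal subgroup of $p$-power index $d$ in $G$ has first Betti number $1+(r-1)d$. For a finitely generated group, $b_1^{(2)}$ is at least the upper limit of the normalized first Betti numbers along a residual chain [LO]. Hence $\dim\mathcal D_G\otimes I_G\ge r$, and the $x_i-1$ form a basis. Taking $G=P$ proves i).

In ii), the closure of $A=\langle a,b\rangle$ is not procyclic. So we can choose $G\supset A$ such that $a$ and $b$ are independent in $H_1(G;\mathbb F_p)$. Then the map
$$H_1(A;\mathcal D_G)\to H_1(G;\mathcal D_G)\cong H_1(P;\mathcal D_P)$$
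is non-zero. It factors through $H_1(A;\mathcal D_P)$, so the image of $\mathcal D_P\otimes I_A$ in $\mathcal D_P\otimes I$ is two-dimensional. ∎

A *fibring* of $P$ is a finite index subgroup $\widetilde P=N\rtimes\langle t\rangle$ with $N$ free, possibly of infinite rank. We write $\phi:\widetilde P\to\mathbb Z$ for the projection.

**Proposition 3.2.** *Let $k$ be a field and let $G\le P$ have finite index. Let $C_*$ be a finite free $kG$-complex such that $\mathcal D_G\otimes C_*$ is acyclic. Then there is a fibring $\widetilde P\le G$ for which $C_*$ is finitely dominated over $kN$.*

*Proof.* We use the following theorem of Kielak [Ki], proved over all fields in [F1]. Given such a complex over a finitely generated RFRS group $G$, there are a finite index subgroup $G'$ and an open set $U=-U\subset H^1(G';\mathbb R)$, whose closure contains $H^1(G;\mathbb R)$, such that the complex is acyclic over the Novikov ring of every character in $U$.

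Let $I_0\subset I$ be the free submodule generated by the $x_i-1$. By (N), $I/I_0$ is a quotient of $\operatorname{Coker}J$, where $J$ has invertible augmentation. Apply the theorem to $J$ over $\mathbb Q$, and then, within the resulting subgroup, to $C_*$ over $k$. Novikov invertibility is an open condition on the character and persists in finite index subgroups.

We obtain $\widetilde P=N\rtimes\langle t\rangle$ such that $J$ is invertible over both rings $\mathbb QN((t^{\pm1}))$, and $C_*$ is acyclic over both rings $kN((t^{\pm1}))$. Acyclicity over both Novikov rings is equivalent to finite domination (Ranicki's criterion, in the twisted form of [HS]). So $C_*$ is finitely dominated over $kN$, and $I/I_0$ is finitely generated over $\mathbb QN$. It remains to show that $N$ is free.

Write $I_0=(\mathbb Q\widetilde P)^s$. By lemma 3.1, extension of scalars gives maps
$$d^\pm=\sum_j d_j^\pm t^j:I\to\mathcal D_N((t^{\pm1}))^s$$
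which are the identity on $I_0$. Since $J$ is Novikov invertible, each $d_j^\pm$ is a $\mathbb QN$-linear map to $(\mathbb QN)^s$. The coordinates of the maps $d_j^+-d_j^-$ factor through $I/I_0$. They therefore span a finite-dimensional right $\mathcal D_N$-space, which is spanned by those with $|j|\le w$, say. Put
$$e=\big((d_j^+)_{j\le w},\ (d_j^-)_{j\ge-w}\big).$$
Each $e(x)$ has finite support, so $e$ maps $I$ to a free $\mathbb QN$-module. Every coordinate of every $d_j^+$ is a right $\mathcal D_N$-combination of coordinates of $e$.

A derivation from a group to a free module gives an action on a tree, with finite edge stabilizers, such that the derivation is inner on each vertex stabilizer [DD, III.8.5 and IV.2]. Apply this to $g\mapsto e(g-1)$ on $N$. If $a,b\ne1$ fix a vertex, then
$$(a-1)^{-1}e(a-1)=(b-1)^{-1}e(b-1).$$
The same relation then holds for $d^+$, so $a$ and $b$ commute by lemma 3.1. Thus the vertex stabilizers are cyclic and the edge stabilizers are trivial, and $N$ is free. ∎

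**Corollary 3.3.** *$P$ is a torsion-free, locally quasiconvex hyperbolic group of cohomological dimension at most $2$, and $H_2(P)=0$. A non-trivial finitely generated subgroup has $\chi=-b_1^{(2)}\le0$, with equality only if it is cyclic.*

*Proof.* By [Li, Corollary 1.2], a finitely generated free-by-cyclic group is hyperbolic and locally quasiconvex unless it contains the mapping torus of a non-trivial finitely generated free group. Such a mapping torus is not cyclic and has $b_1^{(2)}=0$. On the other hand, non-cyclic subgroups of $P$ have $b_1^{(2)}>0$ by lemma 3.1. So a fibring $\widetilde P$, and hence $P$, is hyperbolic and locally quasiconvex.

The bound on the dimension follows from Serre's theorem. Virtually free-by-cyclic groups have $b_2^{(2)}=0$, which gives the last assertion and $\chi(P)=1-\mu$. Hence the free abelian group $H_2(P)$ has rank zero. ∎

We use two consequences freely. If $A,B\le P$ are finitely generated, then each $A\cap gBg^{-1}$ is finitely generated, and it is non-trivial for only finitely many double cosets $AgB$ (cf. [GMRS]). Finitely generated projective $kA$-modules are stably free when $k$ is a field or $\mathbb Z$ [BLR].

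## 4. Link Modules

By stable freeness, the link modules over $kP$ are the cokernels of square matrices with invertible augmentation. A module over a subgroup $G\le P$ is a link module if and only if its induction to $P$ is one. Induction commutes with duality. For a link module $M$ and any module $Y$,
$$\operatorname{Hom}_G(M,kG)=0,\qquad \operatorname{Tor}_1^{kG}(Y,M)\cong\operatorname{Hom}_G(M^\vee,Y).\tag{1}$$

### 4.1. Field Coefficients

Let $k$ be a field and let $G\le P$ have finite index. A *torsion module* over $kG$ is the cokernel of a square matrix which is invertible over $\mathcal D_G$.

**Proposition 4.1.** *i) Let $\widetilde P\le G$ be a fibring. A $kG$-module which is finitely presented over $kN$ is free over $kN$ and is a torsion module.*

*ii) The homology modules of a finite free complex $C_*$ with $\mathcal D_G\otimes C_*$ acyclic are torsion modules. If $k\otimes C_*$ is acyclic, then this hypothesis holds and they are link modules.*

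*iii) Torsion modules form an abelian category, closed under extensions, with objects of finite length and finite-dimensional Hom spaces. Link modules are closed under subobjects and quotients in this category.*

*Proof.* i) The module $M$ is induced from a module $M_0$ over a finitely generated subgroup $C\le N$. Applying $t^j$ shows that it is also induced from $t^jCt^{-j}$. For large $j$, every $N$-conjugate of $t^jCt^{-j}$ meets $C$ trivially, because $\phi$ is constant on each double coset $CgC$. By Mackey's formula $M$ is free over $kC$.

Its summand $M_0$ is therefore projective. So $M$ is projective, and hence free, over the free ideal ring $kN$. It has a presentation matrix $t-A$ over $k\widetilde P$, which is invertible over $\mathcal D_{\widetilde P}$. Since $kG$ has finite global dimension, $M$ also has a finitely generated free resolution of length one over $kG$. That resolution becomes acyclic over $\mathcal D_G$.

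ii) The first assertion follows from proposition 3.2, the coherence of $kN$, and i). If $k\otimes C_*$ is acyclic, lifting a contraction shows that $\mathcal D_G\otimes C_*$ is acyclic. The Künneth spectral sequence then has two columns, so $H_*(G;H_i(C_*))=0$.

iii) Kernels and cokernels are homology modules of mapping cones, so ii) applies. Closure under extensions is clear. Any finite set of torsion modules is free of finite rank over $kN$ for a suitable fibring. A torsion quotient of one of them vanishes over both Novikov rings, so it too is free of finite rank over $kN$. Thus the rank bounds the length, and $H_0(N;-)$ is faithful on maps between the given modules.

Finally, a torsion module is a link module as soon as its coinvariants vanish. This deals with quotients, and the long exact homology sequence deals with subobjects. ∎

For $H\le G$, put $S_H^G=\operatorname{Ker}(k[G/H]\to k)$. We abbreviate $S_H^P$ to $S_H$.

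**Lemma 4.2.** *Let $H\le P$ be dense. Then $S_H$ is a link module over every field, and $H$ is malnormal. No element $h\ne1$ preserves a non-zero finite-dimensional subspace of $S_H$.*

*Proof.* The inclusion of $H$ is a homology equivalence by corollary 3.3, and $S_H=H_1(P,H;kP)$. So proposition 4.1 ii) gives the first assertion.

Let $h$ generate a maximal cyclic subgroup. We claim that a link module $M$ over $\mathbb F_pP$ has no non-zero $h$-invariant vector. The pro-$p$ completed group algebra $\Lambda$ is a local domain, and inverting the presentation matrix embeds $M$ in $(\Lambda/\mathbb F_pP)^r$. Suppose $v\in\Lambda$ and $(h-1)v=u\in\mathbb F_pP$. The subgroup $\langle h\rangle$ is its own centralizer, so it is closed in the pro-$p$ topology. Passing to a finite $p$-quotient shows that the coefficients of $u$ sum to zero on each coset $\langle h\rangle g$. Hence $u\in(h-1)\mathbb F_pP$ and $v\in\mathbb F_pP$, which proves the claim.

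Suppose $h$ had a finite orbit of size greater than one on $P/H$. The sum over that orbit would be an invariant vector of $S_H$ for a suitable $p$. Two fixed points of $h$ would also give an invariant vector. Thus a non-trivial element of $P$ fixes at most one point of $P/H$, which is malnormality. The support of a finite-dimensional invariant subspace is a finite invariant set, so the last assertion follows. ∎

### 4.2. Integrality

**Lemma 4.3.** *i) If $H\le P$ is dense, then $S_H$ is a link module over $\mathbb ZP$.*

*ii) Let $M$ be a link module over $\mathbb ZP$ and let $X\subset\mathbb Q\otimes M$ be a link submodule. Then $M\cap X$ and $M/(M\cap X)$ are link modules over $\mathbb ZP$.*

*Proof.* Call a $\mathbb ZG$-module *good* if it has a finite resolution by finitely generated projectives, has no $\mathbb Z$-torsion, and becomes a torsion module over every prime field. A good module has projective dimension at most one. Otherwise its top Ext module with values in $\mathbb ZG$ would be non-zero and finitely generated, yet would vanish rationally and modulo every prime.

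Hence a $\mathbb ZP$-module with zero coinvariants which is good over a finite index subgroup is a link module. This proves i).

For ii), put $Y=(\mathbb Q\otimes M)/X$ and choose a fibring for which $Y$ is free of finite rank over $\mathbb QN$. Consider the square matrices $\tau$ over $\mathbb Z\widetilde P$ which present $Y$ rationally. The image of each over $\mathbb Z[t^{\pm1}]$ has non-zero determinant. Choose $\tau$ to minimize the content of that determinant.

The ring $\mathbb F_p\widetilde P$ is a pseudo-Sylvester domain [HL]. This means that a square matrix which is singular over its division ring of fractions factors through a smaller rank, after an identity block is added. If $\tau$ were singular modulo $p$, we could therefore write $\tau\oplus1=AB+pZ$, with $A$ of size $r\times(r-1)$. The matrix
$$\begin{pmatrix}Z&A\\-B&p\,1_{r-1}\end{pmatrix}$$
also presents $Y$, and its determinant is that of $\tau$ divided by $p$. This contradicts the choice of $\tau$. So $Y'=\operatorname{Coker}\tau$ is a good lattice in $Y$.

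Let $\overline M$ be the image of $M$ in $Y$. After scaling $Y'$, we have $aY'\subset\overline M\subset Y'$ for some $a\ge1$. If $p$ divides $a$, put $Y''=\overline M+pY'$. The quotient $Y'/Y''$ is the cokernel of $M/pM\to Y'/pY'$, so it is a torsion module over $\mathbb F_p\widetilde P$. The exact sequence
$$0\to Y'/Y''\to Y''/pY''\to Y'/pY'\to Y'/Y''\to0$$
shows that $Y''$ is good. Moreover $(a/p)Y''\subset\overline M$. By induction $\overline M$ is good, so it is a link module. So is the kernel of $M\to\overline M$. ∎

## 5. Supports

In sections 5 to 7 the coefficients are rational unless stated otherwise. Tensor products over $\mathbb Q$ carry the diagonal action.

### 5.1. Decompositions

Let $Y$ be a link module which is free over $\mathbb QN$ with finite basis $e$. Let $C\le N$ be finitely generated and put $Y_0=\mathbb QC\,e$. The *level* of a coset $hC\subset\widetilde P$ is $\phi(h)$. For each $j$ there is a decomposition
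$$Y=\bigoplus_{hC\text{ of level }j}hY_0 .\tag{2}$$

Fix $j_0$ such that $C$ acts freely on the cosets of level $j_0$. The basis $e$ has non-zero components in finitely many summands of that level. Let $V$ be the sum of the projections of $Y_0$ to these summands. Since the action is free, $V$ is finite-dimensional. The projection of $Y_0$ to any summand of level $j_0$ lies in $cV$ for some $c\in C$. In particular, the translates of $V$ span $Y$.

**Lemma 5.1.** *Let $X,Y,Z$ be link modules over $\mathbb QP$ and let $f:X\to Y\otimes Z$ be non-zero. Then $f(X)$ is a link module. Moreover, some $h\ne1$ preserves a non-zero finite-dimensional subspace in each of $f(X)$, $Y$ and $Z$.*

*Proof.* Choose one fibring for all three modules. The image $f(X)$ is a finitely generated submodule of a free $\mathbb QN$-module, so it is free. It is a link module by proposition 4.1.

Take $C$ so large that $f(X_0)\subset Y_0\otimes Z_0$. Then $f(hX_0)\subset hY_0\otimes hZ_0$ for every $h$. Choose $x$ such that $f(x)$ is non-zero and has least tensor rank. At each level, the tensor rank of $f(x)$ is the sum of the ranks of the images of the components of $x$. So only one of these images is non-zero.

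Define a *line* to be a sequence $\ell=(h_jC)_{j\in\mathbb Z}$ with one coset of each level, and put $Y_\ell=\bigcap_jh_jY_0$. We have shown that $f(x)\in Y_\ell\otimes Z_\ell$ for some line $\ell$.

The spaces $Y_{\ell'}$ for distinct lines are independent. If $\ell'$ contains the coset $C$, then $Y_{\ell'}$ lies in some $cV$. Hence every $Y_{\ell'}$ is finite-dimensional, and there are only finitely many $C$-orbits of lines through $C$ with $Y_{\ell'}\ne0$. Two of the lines $h_j^{-1}\ell$ therefore lie in the same orbit. So some $h$ with $\phi(h)\ne0$ fixes $\ell$. This element preserves the finite-dimensional spaces $Y_\ell$, $Z_\ell$ and $f(X)\cap(Y_\ell\otimes Z_\ell)$. ∎

Call a module *primitive* if it is not induced from a proper subgroup. The dual of a primitive link module is primitive.

**Lemma 5.2.** *Every simple link module $Y$ over $\mathbb QP$ is induced from a primitive module over a finitely generated subgroup.*

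*Proof.* Choose $C$ so that the matrices by which $t^{\pm1}$ act on $e$ are invertible over $\mathbb QC$. Since $\widetilde P$ is finitely presented, we may enlarge $C$ so that $\widetilde P$ is an HNN extension over $C$ with stable letter $t$ [BS]. Put $N^\pm=\langle t^jCt^{-j}:\pm j\ge0\rangle$ and $Y^\pm=\mathbb QN^\pm e$. Then $N^+\cap N^-=C$, so $Y^+\cap Y^-=Y_0$.

Consider any *grading* of $Y$, that is, a direct sum decomposition into subspaces permuted by $P$. The subspaces $t^{-j}Y^+=\mathbb Q[t^{-j}N^+t^j]\,e$, for $j\ge0$, exhaust $Y$. One of them contains all the homogeneous components of $e$, and is therefore a graded subspace. So $Y^+$ is graded, and likewise $Y^-$ and $Y_0$. The projections in (2) thus respect the grading, and $V$ is graded.

The space $V$ is finite-dimensional and does not depend on the grading. Given a chain of gradings ordered by refinement, $V$ is therefore spanned by vectors which are homogeneous for all of them. So is $Y$, and the chain has a common refinement. By Zorn's lemma there is a grading with no proper refinement.

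Since $Y$ is simple, $P$ permutes its non-zero summands transitively. Thus $Y=\operatorname{Ind}_B^PM_0$ with $M_0$ primitive. Being finitely presented, $M_0$ is induced from a finitely generated subgroup of $B$, which must be $B$ itself. ∎

### 5.2. Witt Classes

**Proposition 5.3.** *Let $H\le P$ be dense. Induction of link modules is fully faithful and preserves simplicity. It preserves anisotropy of forms, and $W^\epsilon(H)\to W^\epsilon(P)$ is injective.*

*Proof.* By malnormality, the restriction of $\operatorname{Ind}M$ to $H$ is the sum of $M$ and a free module. Full faithfulness follows from (1).

Let $X\subset\operatorname{Ind}M$ be a link submodule. Sending $x=\sum_{i\in P/H}x_i$ to $\sum i\otimes x_i$ defines a map
$$X\to S_H\otimes(\operatorname{Ind}M/X).$$
This map is zero by lemmas 5.1 and 4.2. So $X$ contains the components of its elements, and $X=\operatorname{Ind}(X\cap M)$. The remaining assertions follow, because each Witt class has an anisotropic representative which is unique up to isometry. ∎

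**Proposition 5.4.** *Let $\omega\in W^\epsilon(P)$. There are non-trivial finitely generated subgroups $A_1,\dots,A_r$, and forms $\beta_i$ on link modules over $\mathbb QA_i$, such that:*

*i) $\omega=\sum\operatorname{Ind}\beta_i$;*

*ii) $\omega$ is induced from a dense subgroup $H$ if and only if every $A_i$ is conjugate into $H$.*

*Proof.* The anisotropic representative of $\omega$ is an orthogonal sum of forms $(M,\beta)$ with $M$ simple. If $\omega$ is induced from $H$, then so is each $M$, by proposition 5.3. Write $M=\operatorname{Ind}_B^PM_0$ with $M_0$ primitive.

For a $G$-module $Y$, let $r_G(Y)$ be the common kernel of all maps $Y\to\mathbb QG$. This operation commutes with direct sums and with induction. If $G$ is malnormal and $M=\operatorname{Ind}_G^PM_G$, then $r_G(M)=M_G$.

Suppose $M=\operatorname{Ind}_H^PM_H$ with $H$ dense. Mackey's formula gives
$$M_H=r_H(M)=\bigoplus_{HgB}\operatorname{Ind}_{H\cap gBg^{-1}}^H\ r_{H\cap gBg^{-1}}(gM_0).$$
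Since $M_H$ is simple, only one term is non-zero. After conjugating $H$, it is the term with $g=1$. Then $M_0$ is induced from $H\cap B$, so $B\le H$.

Let $A$ be the intersection of all dense subgroups containing $B$. It is malnormal. The map $\beta$ carries $r_A(M)$ to $r_A(M^\vee)$, so $\beta$ is induced from $A$. It is therefore induced from a finitely generated subgroup lying between $B$ and $A$. These subgroups, one for each summand $(M,\beta)$, have the required properties. ∎

Given a triple $T=(P,m,\omega)$, let $\mathcal H$ be the family consisting of the $A_i$ and the cyclic groups $\langle m_j\rangle$. Call a dense subgroup *full* if it contains a conjugate of every member of $\mathcal H$. By malnormality and proposition 5.3, a full subgroup has a unique triple structure for which its inclusion is a morphism. By proposition 5.4, these are all the ancestors of $T$, up to isomorphism.

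## 6. Common Ancestors

A common ancestor cannot in general be obtained by intersecting subgroups. The model to keep in mind is a homology cobordism between two surfaces with the same boundary. The two surface groups may meet only in their peripheral subgroups, and yet they are isomorphic relative to those subgroups. We show that this is essentially the only difficulty.

### 6.1. Submodules and Subgroups

**Lemma 6.1.** *Let $K\le P$ be dense. Every simple link submodule $X\subset S_K$ has the form $\operatorname{Ind}_{K_1}^PS_K^{K_1}$, where $K_1$ is a dense subgroup containing $K$.*

*Proof.* Put $\Omega=\mathbb Q[P/K]/X$ and $Y=S_K/X$. The diagonal map of $P/K$ induces $f:X\to\Omega\otimes\Omega$. Applying the augmentation to either factor kills $f$, so $f$ takes values in $Y\otimes Y$. If $f\ne0$, then $f(X)\cong X$ by simplicity, and lemma 5.1 contradicts lemma 4.2. Hence $f=0$, and $\Omega$ is a quotient coalgebra of $\mathbb Q[P/K]$.

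Distinct group-like elements are linearly independent. So $\Omega=\mathbb Q[P/K_1]$ for some $K_1\ge K$, and $X$ has the stated form. By lemma 4.3, $S_K^{K_1}$ is a link module over $\mathbb ZK_1$. Thus $K_1$ is finitely generated and $H_*(K_1,K;\mathbb Z)=0$. It is dense by Stallings' theorem. ∎

### 6.2. Amalgams

The next argument is a linear version of Kropholler's crossing argument for almost invariant sets [Kr].

**Lemma 6.2.** *Let $H\le G$ be malnormal, with $S_H^G$ a link module, and put $\Omega=G/H$. Let $E$ be a $\mathbb QH$-module and let*
$$f:S_H^G\to\operatorname{Ind}_H^GE=\bigoplus_{x\in\Omega}E_x$$
*be a $G$-map. There is a $G$-invariant family of subsets of $\Omega$, called blocks, whose incidence graph with $\Omega$ is a tree. For each block there are elements $w_y\in E_y$ such that $f(y-z)=w_y-w_z$ for all $y,z$ in the block.*

*Proof.* Write $f_x$ for the components of $f$. Say that $x$ *separates* $y$ from $z$ if $x\ne y,z$ and $f_x(y-z)\ne0$. Only finitely many points separate a given pair. Put
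$$\Phi(z)=\big(f_x(z-y)\otimes f_y(z-x)\big)_{x\ne y}.$$

Each difference $\Phi(z)-\Phi(z')$ has finite support. Indeed, its $(x,y)$ term vanishes unless $f_x(z-z')\ne0$ or $f_y(z-z')\ne0$, and once one index is fixed only finitely many values of the other contribute. So $\Phi$ defines a $G$-map
$$S_H^G\to\bigoplus_{x\ne y}E_x\otimes E_y .$$
The target is free by malnormality, so this map is zero by (1). The $(x,y)$ term of $\Phi(z)$ is therefore independent of $z$, and it vanishes at $z=x$. We conclude:

$(*)$ *If $x$ separates $y$ from $z$, then $y$ does not separate $x$ from $z$.*

Join two points by an edge if no point separates them. We claim that this graph is connected. Suppose $x$ separates $y$ from $z$, and $w$ separates $y$ from $x$. By $(*)$, $x$ does not separate $w$ from $y$, so it separates $w$ from $z$. By $(*)$ again, $w$ does not separate $x$ from $z$, so it separates $y$ from $z$. The claim follows by induction on the number of separating points.

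Two points on an embedded circuit are joined by a path avoiding any given third point, so they are adjacent. Take the blocks to be the maximal 2-connected subgraphs, including bridges. They are complete graphs, and their incidence graph is a tree. Each $f_x$ vanishes on differences of points of a block other than $x$. So we may put $w_y=f_y(y-z)$ for any other point $z$ of the block. ∎

Note that $S_H^G$ is the direct sum, over the blocks, of the spaces spanned by differences of points of a block.

**Lemma 6.3.** *Let $H\le P$ be dense. Suppose $S_H\cong\operatorname{Ind}_B^PM_0$ is simple and $M_0$ is primitive. After conjugating $H$, we have*
$$P=H*_\Sigma B,\qquad \Sigma=H\cap B,\qquad M_0\cong S_\Sigma^B .$$
*Moreover $\operatorname{Hom}_B(S_\Sigma^B,\operatorname{Ind}_\Sigma^BE)\cong E^\Sigma$, naturally in the $\mathbb Q\Sigma$-module $E$.*

*Proof.* Apply lemma 6.2 to the map which records the grading by $P/B$:
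$$\delta:S_H\to\mathbb Q[P/B]\otimes S_H\subset\operatorname{Ind}_H^P\mathbb Q[P/B].$$
On a block, $\delta(y-z)=u_y\otimes y-u_z\otimes z$. Applying the augmentation to the second factor gives $u_y=u_z$. So the differences from one block all lie in a single summand of the grading. By simplicity and primitivity, the decomposition by blocks is equal to the grading.

Thus $P$ acts on the incidence tree with two orbits of vertices, whose stabilizers are conjugate to $H$ and $B$. Since $H$ generates $H_1(P)$, the quotient graph is a single edge. This proves the first assertion.

Now apply lemma 6.2 to a map $S_\Sigma^B\to\operatorname{Ind}_\Sigma^BE$. By simplicity and primitivity there is only one block. So the map is the restriction of $b\Sigma\mapsto b\otimes w$, for a unique $w\in E^\Sigma$. ∎

### 6.3. Surfaces

**Lemma 6.4.** *Suppose $\Sigma$ and $\Sigma'$ are subgroups of the same group $B$, each obtained as in lemma 6.3, and that $(S_\Sigma^B)^\vee\cong S_{\Sigma'}^B$. Then there is an isomorphism $\psi:\Sigma'\to\Sigma$ whose restriction to each subgroup $\Sigma'\cap b\Sigma b^{-1}$, for $b\in B$, is $c\mapsto b^{-1}cb$ followed by a conjugation in $\Sigma$.*

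*Proof.* Let $\mathcal C$ be the finite family of non-trivial stabilizers for the action of $\Sigma'$ on $B/\Sigma$, with one member for each such orbit. By (1) and lemma 6.3,
$$H_2(\Sigma',\mathcal C;E)=\operatorname{Tor}_1^{\mathbb Q\Sigma'}(E,S_\Sigma^B)\cong\operatorname{Hom}_B(S_{\Sigma'}^B,\operatorname{Ind}_{\Sigma'}^BE)\cong E^{\Sigma'} .$$
The pair $(\Sigma',\mathcal C)$ has finite type, and has dimension at most two because $S_\Sigma^B$ has projective dimension one. So the functor on the left is represented by $H^2(\Sigma',\mathcal C;\mathbb Q\Sigma')$. By Yoneda's lemma this module is $\mathbb Q$.

Suppose $\mathcal C$ is non-empty. Choose a finitely generated free resolution $P_1\to P_0$ of $\operatorname{Ker}(\bigoplus_{C\in\mathcal C}\mathbb Q[\Sigma'/C]\to\mathbb Q)$. Dualizing gives
$$0\to H^1(\Sigma',\mathcal C;\mathbb Q\Sigma')\to P_0^*\to P_1^*\to\mathbb Q\to0 .$$
The first term is projective of rank $\sum_{C\in\mathcal C}\chi(C)$. By corollary 3.3 it vanishes, and every $C$ is cyclic. Thus $(\Sigma',\mathcal C)$ is a two-dimensional Poincaré duality pair over $\mathbb Q$. Its double $\Gamma$ has $H^2(\Gamma;\mathbb Q\Gamma)=\mathbb Q$, by the Mayer–Vietoris argument of [BE]. If $\mathcal C$ is empty, put $\Gamma=\Sigma'$.

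By Bowditch's theorem [Bo], a torsion-free finitely presented group with $H^2(\Gamma;\mathbb Q\Gamma)=\mathbb Q$ is a closed surface group. The group $\Sigma'$ is not cyclic, because $\chi(\Sigma')=\chi(B)$ and $\Sigma'$ is proper and malnormal in $B$. Cyclic splittings of surface groups are geometric. So $\Sigma'$ is the group of a compact surface with boundary subgroups $\mathcal C$. This surface is orientable, since $H_2(\Sigma',\mathcal C;\mathbb Q)\ne0$. By symmetry the same holds for $\Sigma$.

The boundary circles of both surfaces are indexed by the $B$-orbits in $B/\Sigma\times B/\Sigma'$ with non-trivial stabilizer. Corresponding circles are conjugate in $B$. Both surface groups have the rational homology of $B$, because $S_\Sigma^B$ and $S_{\Sigma'}^B$ are link modules. Hence the surfaces have the same genus, and their boundary circles satisfy the same homology relation. There is therefore a homeomorphism which matches the oriented boundary circles. It induces $\psi$. ∎

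### 6.4. Proof of Theorem B i)

**Proposition 6.5.** *Let $H$ and $K$ be full subgroups for a triple $(P,m,\omega)$, with $S_H$ simple. Then their triples have a common ancestor.*

*Proof.* It suffices to find a parafree group $Q$ containing copies of the members of $\mathcal H$, together with dense maps $Q\to H$ and $Q\to K$ which restrict on each member to conjugations in $P$. The meridians and the forms $\beta_i$ then make $Q$ a triple. Both maps are morphisms, by malnormality and proposition 5.3.

Let $\mathcal A$ be the finite family of non-trivial stabilizers $K\cap gHg^{-1}$ for the action of $K$ on $P/H$, with one member for each such orbit. Every member of $\mathcal H$ is conjugate into a member of $\mathcal A$. In particular $\mathcal A$ generates $H_1(K;\mathbb Z)$. By (1),
$$H_2(K,\mathcal A;\mathbb Q)=\operatorname{Tor}_1^{\mathbb QP}(\mathbb Q[P/K],S_H)\cong\operatorname{Hom}_P(S_H^\vee,\mathbb Q[P/K])=\operatorname{Hom}_P(S_H^\vee,S_K).$$

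*Case 1: this group is zero.* The integral module $S_H$ has projective dimension one. So $H_2(K,\mathcal A;\mathbb Z)$ is torsion-free, hence zero, and $H_3(K,\mathcal A;\mathbb Z)=0$.

The free product $Q$ of the members of $\mathcal A$ therefore has $H_1(Q)\cong H_1(K)$ and $H_2(Q)=0$. A free product of residually $p$ groups is residually $p$, so $Q$ is parafree. Map each factor $K\cap gHg^{-1}$ to $K$ by inclusion and to $H$ by $a\mapsto g^{-1}ag$.

*Case 2: this group is non-zero.* Then the simple module $S_H^\vee$ embeds in $S_K$. By lemma 6.1, its image is $\operatorname{Ind}_{K_1}^PS_K^{K_1}$ for a dense subgroup $K_1\ge K$. Write $S_K^{K_1}=\operatorname{Ind}_B^{K_1}M_0$ with $M_0$ primitive. Then $S_H\cong\operatorname{Ind}_B^PM_0^\vee$. Apply lemma 6.3 twice. After conjugating $H$ in $P$ and $K$ in $K_1$, we have
$$P=H*_\Sigma B,\qquad K_1=K*_{\Sigma'}B,\qquad (S_\Sigma^B)^\vee\cong S_{\Sigma'}^B .$$

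Let $K$ act on the Bass–Serre tree of $P$. The quotient graph is a tree, since elliptic elements generate $H_1(K)$. Suppose a vertex $gB$ has non-trivial stabilizer in $K$. Malnormality of $K_1$ gives $g\in K_1$. In the Bass–Serre tree of $K_1$, that stabilizer fixes the path from the vertex $K$ to $gB$. By malnormality of $K$, this path is a single edge, so $g\in KB$.

Thus $K$ is the fundamental group of a tree of groups. The non-trivial vertex groups are $\Sigma'$ and the members of $\mathcal A$. The non-trivial edge groups have the form $\Sigma'\cap b\Sigma b^{-1}$.

Map $\Sigma'$ to $H$ by the isomorphism $\psi$ of lemma 6.4, and map each $K\cap gHg^{-1}$ to $H$ by $a\mapsto g^{-1}ag$. On every edge group the two maps agree up to conjugation in $H$. Adjusting by conjugations along the tree gives a homomorphism $K\to H$ which is a conjugation on each member of $\mathcal A$. It is dense, because $\mathcal A$ generates $H_1(K)$. So we may take $Q=K$. ∎

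Now let $H$ and $K$ be arbitrary full subgroups. Since $S_H$ has finite length, repeated use of lemma 6.1 gives dense subgroups
$$H=H_0<H_1<\dots<H_l=P$$
with each $S_{H_i}^{H_{i+1}}$ simple. All of them are full.

Put $Q_l=K$. Given an ancestor $Q_{i+1}$ of $H_{i+1}$, apply proposition 6.5 inside the triple of $H_{i+1}$. We obtain a common ancestor $Q_i$ of $H_i$ and $Q_{i+1}$. Then $Q_0$ is a common ancestor of $H$ and $K$. ∎

## 7. Minimal Triples

We prove theorem B ii). Two minimal ancestors of a triple have a common ancestor, which is isomorphic to both. So only existence remains, and we may assume $\mu\ge2$. The first step follows the method of Louder and Wilton [LW].

**Lemma 7.1.** *The number of elements needed to generate a dense subgroup of $P$ is bounded.*

*Proof.* Fix a fibring $\widetilde P$. By [FH], it is the group of the mapping torus $Z$ of a monomorphism from a free factor of a finitely generated free group into that free group. The factor is proper because $\chi(\widetilde P)<0$. It has finite height because it is quasiconvex [GMRS].

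By [AW, Theorem 1.3] there is then a constant $c>0$ with the following property. Let $Y\to Z$ be a combinatorial immersion of a compact connected complex without free faces or isolated edges. Then either $\pi_1Y=1$, or $\chi(Y)\le-c|Y|$, where $|Y|$ is the number of 2-cells.

A finitely generated subgroup $G\le\widetilde P$ is finitely presented. By folding, it is the fundamental group of a compact complex immersed in $Z$. Collapse free faces and cut isolated edges. We obtain $G=\pi_1Y_1*\dots*\pi_1Y_s*F_r$, with $\chi(Y_i)\le-c|Y_i|$ for each $i$. Hence
$$1+b_1^{(2)}(G)=r+\sum_i\big(1+b_1^{(2)}(\pi_1Y_i)\big)\ \ge\ r+\sum_i(1+c|Y_i|).$$
So the number of generators of $G$ is bounded in terms of $b_1^{(2)}(G)$. If $Q$ is dense, then $Q\cap\widetilde P$ has index at most $d=[P:\widetilde P]$ in $Q$, and has $b_1^{(2)}\le d(\mu-1)$. ∎

**Lemma 7.2.** *Given a triple, there is a finite set $\mathcal F$ of conjugacy classes of subgroups of $P$ with the following property. Every full subgroup is a free product of subgroups from $\mathcal F$, such that each member of $\mathcal H$ is conjugate into a factor, and each factor is freely indecomposable relative to the conjugates of members of $\mathcal H$ which it contains.*

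*Proof.* Kapovich and Weidmann attach to each non-trivial subgroup $U$ an invariant hull $X(U)$ in the Cayley graph. It is cocompact when $U$ is quasiconvex. Their theorem [KW, Theorem 2.4] concerns a subgroup $Q=\langle U_1,\dots,U_s,h_1,\dots,h_r\rangle$. Either $Q=U_1*\dots*U_s*F(h_1,\dots,h_r)$, or, after conjugating the $U_i$ within $Q$ and applying Nielsen moves to the $h_j$, one of the following holds:

- two hulls $X(U_i)$ and $X(U_{i'})$ are within distance $\kappa$;
- some $X(U_i)$ and $h_jX(U_i)$ are within distance $\kappa$;
- some $h_j$ moves a point by at most $\kappa$.

The constant $\kappa$ depends only on $P$ and a bound for $r+s$.

Let $Q$ be full. Start with the $U_i$ conjugate to the members of $\mathcal H$, and with $r$ bounded as in lemma 7.1. In the three cases, replace the entries concerned by $\langle U_i,U_{i'}\rangle$, $\langle U_i,h_j\rangle$ or $\langle h_j\rangle$ respectively, discarding a trivial group. If the old subgroups range over finitely many conjugacy classes, then by cocompactness so does the new one.

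Each step lowers $2r+s$. So after boundedly many steps we reach a free product. Finally, replace each of the finitely many possible factors by its relative Grushko decomposition. No free part remains, because $\mathcal H$ generates $H_1(Q)$. ∎

Associate to a full subgroup the set of conjugacy classes of its factors. Order these finitely many sets by saying that one precedes another if each of its members is conjugate into a member of the other. This is a partial order, since the factors of a full subgroup form a malnormal family in $P$. Choose a full subgroup $Q$ whose set is minimal.

Let $Q'\le Q$ be full. By malnormality, every conjugate of a member of $\mathcal H$ which lies in $Q$ is elliptic in the free splitting of $Q$. So every factor of $Q'$ is elliptic too. By minimality, $Q'$ and $Q$ have the same factors up to conjugacy. There is therefore an isomorphism $Q\to Q'$ which is a conjugation on each factor, and it is an isomorphism of triples. Hence $Q$ is minimal, and theorem B is proved. ∎

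## 8. Surgery

### 8.1. The Blanchfield Form

Put $R=\mathbb QP$.

**Lemma 8.1.** *Let $Z$ be a finite connected complex, and let $Z\to BP$ induce an isomorphism on rational homology in degrees at most $n$. Then $H_j(Z;R)$ is a link module for $1\le j<n$, and a quotient of one for $j=n$. Consequently $H^{q+1}(Z;R)\cong H_q(Z;R)^\vee$.*

*Proof.* The complex $C_*(BP,Z;R)$ becomes exact in degrees at most $n+1$ after augmentation. Discard all cells of dimension greater than $n+2$, and enough $(n+2)$-cells to make the augmented complex acyclic. Then apply proposition 4.1 ii), noting that $H_{j+1}(BP,Z;R)=H_j(Z;R)$ for $j\ge1$. The last assertion follows from the universal coefficient spectral sequence, since $R$ has global dimension at most two. ∎

The lemma applies to the exterior $X$ of a link. The boundary of $X$ has $R$-homology only in degrees $0$ and $n$. So Poincaré duality gives the non-singular $\epsilon$-hermitian Blanchfield form
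$$H_q(X;R)\cong H_q(X,\partial X;R)\cong H^{q+1}(X;R)\cong H_q(X;R)^\vee ,$$
as in [Du]. Taking $P=\pi/\gamma_\infty\pi$ defines $T(L)$.

**Proposition 8.2.** *The triples of cobordant links are ancestors of a common triple.*

*Proof.* Let $Z$ be the exterior of a cobordism, and let $X_0$ and $X_1$ be the link exteriors. The group $P=\pi_1Z/\gamma_\infty\pi_1Z$ is parafree by Stallings' theorem, and corresponding meridians are conjugate in it. Put $Y=\partial Z$. Then $H_q(Y;R)=H_q(X_0;R)\oplus H_q(X_1;R)$. In the exact sequence
$$H_{q+1}(Z,Y;R)\to H_q(Y;R)\to H_q(Z;R),$$
the first map is dual to the second, by lemma 8.1. Its image is therefore a lagrangian. So the two Witt classes agree in $W^\epsilon(P)$. ∎

### 8.2. Proof of Theorem A

By proposition 8.2 and theorem B, cobordant links have isomorphic minimal triples. The converse is contained in the next proposition, which uses the homology surgery method of Cappell and Shaneson [CS1].

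**Proposition 8.3.** *If $T(L^0)$ and $T(L^1)$ have a common ancestor, then $L^0$ and $L^1$ are cobordant.*

*Proof.* Let $G_0$, $G_1$ and $Q$ be the groups of the three triples. The amalgam $G_0*_QG_1$ has $H_1=\mathbb Z^\mu$ and $H_2=0$. So its largest residually nilpotent quotient $P$ is parafree. The meridians normally generate $P$, corresponding meridians are conjugate in $P$, and the two Witt classes $\omega_0$ and $\omega_1$ agree in $W^\epsilon(P)$.

*Step 1: the components.* Let $P\to\mathbb Z$ be dual to $m_j$. Base change along this map is exact on link modules and commutes with duality. By the Künneth spectral sequence, it takes $H_q(X_i;R)$ to $H_q(X_i;\mathbb Q[\mathbb Z])$.

Filling in the other components does not change the latter module. Indeed, the relative homology is free and lies in degrees $2$ and $n+2$, while the Alexander modules of a knot are torsion. So the $j$th components of the two links have Witt equivalent rational Blanchfield forms. They are therefore cobordant knots [Le1, Ke]. Let $U_j\subset S^{n+2}\times[0,1]$ be a tubular neighbourhood of a knot cobordism between them.

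*Step 2: a framed bordism.* Join $X_0$ to $-X_1$ by the circle bundles of the $U_j$. This gives a closed stably framed manifold $Y$ with a map to $BP$.

The space $BP$ has the stable homotopy type of a wedge of $\mu$ circles. So its framed bordism is detected by the $\mu$ maps $BP\to S^1$. Over the $j$th circle, attaching the $U_i$ with $i\ne j$ gives a bordism from $Y$ to the boundary of the exterior of $U_j$. Hence $Y=\partial Z$ for some framed manifold $Z^{2q+2}$ over $BP$.

Adding all the $U_j$ and two discs to $Z$ gives a closed framed manifold $\widehat Z$. After taking the connected sum of $Z$ with $-\widehat Z$, we may assume that this closed manifold is framed null-bordant. By surgery below the middle dimension, make $Z\to BP$ $(q+1)$-connected. Then $H_*(Z,X_0;\mathbb Z)$ is concentrated in degree $q+1$. There it equals $H_{q+1}(Z;\mathbb Z)$, which is free and has unimodular intersection form. This group is the module of coinvariants of the finitely generated $\mathbb ZP$-module $\pi_{q+1}Z$.

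Choose a free $\mathbb ZP$-module $E$ and a map $E\to\pi_{q+1}Z$ which is an isomorphism on coinvariants. Intersections and self-intersections of framed spheres give an $\epsilon$-quadratic form $(E,\lambda,\nu)$ [Wa, §5]. The cokernel $M=E^*/E$ of $\lambda$ is a link module over $\mathbb ZP$, with linking form $\lambda^{-1}$.

*Step 3: the Witt class of $\mathbb Q\otimes M$.* Write $E_{\mathbb Q}=\mathbb Q\otimes E$, and let $E'$ be the image of $H_{q+1}(Z;R)$ in $E_{\mathbb Q}^*$. By (N), the cokernel of $E_{\mathbb Q}\to H_{q+1}(Z;R)$ is a quotient of a link module. So $\mathcal N=E'/E_{\mathbb Q}$ is a link submodule of $\mathbb Q\otimes M$, and
$$H_{q+1}(Z,Y;R)\cong\operatorname{Hom}(H_{q+1}(Z;R),R)=(E')^* .$$
Thus $\mathcal N$ is isotropic, and
$$\mathcal N^\perp/\mathcal N=(E')^*/E'=H_q(Y;R).$$
The induced form is the Blanchfield form of $Y$, up to sign. So $\mathbb Q\otimes M$ represents $\pm(\omega_0-\omega_1)$.

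*Step 4: an integral lagrangian.* Since $\omega_0=\omega_1$, the form on $\mathbb Q\otimes M$ is stably metabolic, and hence metabolic [Sh, chapter 5]. Intersect a lagrangian with $M$. By lemma 4.3 we obtain a link submodule $\mathcal L\subset M$ whose quotient is a link module. Both $\mathcal L$ and $\mathcal L^\perp$ are pure, and they agree rationally, so $\mathcal L=\mathcal L^\perp$.

The preimage $E''\subset E^*$ of $\mathcal L$ is stably free, and $\lambda$ extends to a non-singular form on it. Moreover $E$ and $E''$ have the same coinvariants. Since $P$ is torsion-free, quadratic refinements of a hermitian form over $\mathbb ZP$ correspond bijectively to quadratic refinements of its augmentation. So $\nu$ also extends to $E''$.

The assembly map is an isomorphism for torsion-free hyperbolic groups [BL], so
$$L_{2q+2}(\mathbb ZP)=L_{2q+2}(\mathbb Z)\oplus L_{2q+1}(\mathbb Z)^\mu=L_{2q+2}(\mathbb Z).$$
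The class of $E''$ is thus the surgery obstruction of $\widehat Z$, which is zero. Choose a hyperbolic form $\mathbf H$ such that $E''\oplus\mathbf H$ is free and has a lagrangian.

*Step 5: surgery.* The form $(-E'')\oplus E''\oplus\mathbf H$ is hyperbolic. After enlarging $\mathbf H$, we can add it to $E$ by taking connected sums of $Z$ with copies of $S^{q+1}\times S^{q+1}$.

Take the diagonal copy of $E$ in $E\oplus(-E'')$, together with the lagrangian of $E''\oplus\mathbf H$. Both $\lambda$ and $\nu$ vanish on this submodule, and its image in $H_{q+1}(Z;\mathbb Z)$ is a lagrangian summand. Since $2q+2\ge6$, a basis of that summand is represented by disjoint framed embedded spheres [Wa, §5]. Surgery on them gives $Z'$ with $\pi_1Z'=P$ and $H_*(Z',X_0;\mathbb Z)=0$.

The meridians normally generate $P$, so $Z'\cup\bigcup_jU_j$ is a simply connected $h$-cobordism between spheres. It is therefore $S^{n+2}\times[0,1]$. The cores of the $U_j$ form a cobordism from $L^0$ to the image of $L^1$ under an orientation preserving diffeomorphism. That image is isotopic to $L^1$, because $L^1$ lies in a disc. ∎

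### 8.3. Proof of Theorem C

Let $q\ge3$, and suppose that the $m_i$ normally generate $P$. Embed a finite model of $BP$ of dimension at most three in $\mathbb R^{n+3}$, and take a regular neighbourhood. Attach 2-handles along the $m_i$. The result is contractible and has simply connected boundary, so it is a disc. The belt spheres form a slice link with group $P$ and meridians $m_i$. Its exterior $X$ has $H_q(X;\mathbb ZP)=0$.

Let $(E,\lambda,\nu)$ be a quadratic form over $\mathbb ZP$ which becomes non-singular over $\mathbb Z$. Adding a unimodular form over $\mathbb Z$ does not change its linking form. So we may assume that its augmentation is zero in $L_{2q+2}(\mathbb Z)$.

Attach $(q+1)$-handles to $X\times[0,1]$ to realize the form, as in [Wa, §5] and [CS1, §1]. The new end $X'$ has group $P$ and the integral homology of $X$. Filling in the tubes gives a homotopy sphere, which is standard because it bounds a framed manifold with zero surgery obstruction. The resulting link has Blanchfield form $\pm\lambda^{-1}$. Tying local knots with infinite cyclic group in its components adds arbitrary knot classes. So every integral $\omega$ is realized.

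Conversely, let $L^0$ have triple $(P,m,\omega_0)$. Its meridians normally generate $P$. Let $L^1$ be the slice link constructed above, with local knots tied so that its components are cobordant to those of $L^0$. Its class $\omega_1$ is a sum of induced knot classes. Steps 2 and 3 of proposition 8.3 apply to these two links. They show that $\omega_0-\omega_1$ is presented by a quadratic form which is non-singular over $\mathbb Z$. Hence $\omega_0$ is integral. The last assertion of theorem C follows from theorem A. ∎
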